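\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem*{Rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\WW}{\mathbb W}
\newcommand{\VV}{\mathbb V}
\newcommand{\Zl}{\overline{\mathbb Z}_\ell}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\Spt}{\widetilde{\operatorname{Sp}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
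\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\G}{\mathcal G}
\renewcommand{\SS}{\mathcal S}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}

\title[Integral correspondences]{Integral Correspondences in every depth\\ for the metaplectic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a local field of odd residual characteristic $p$, and for any prime $\ell\nmid 2p$, we prove that the category of all smooth genuine $\Zl$-representations of the metaplectic group is equivalent to the product of the corresponding categories for the two odd special orthogonal groups of the same rank. This was known for complex representations of $p$-adic groups. The integral statement shows that the two sides have the same $\ell$-modular representation theory and the same decomposition numbers.
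\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be a nonarchimedean local field of odd residual characteristic $p$; the characteristic of $k$ may be $0$ or $p$. Let $\Spt(W)$ be the metaplectic double cover attached to a symplectic space $W$ of dimension $2n$. Let $V^+$ and $V^-$ be the split and non-split quadratic spaces of dimension $2n+1$ and trivial discriminant. For a commutative ring $A$, write $\G_n(A)$ for the category of smooth genuine representations of $\Spt(W)$ on $A$-modules. Write $\SS_n(A)$ for the product of the categories of smooth representations of $\SO(V^+)$ and $\SO(V^-)$ on $A$-modules.

For $A=\mathbb C$, Gan and Savin \cite{GS2} matched the Bernstein components of the two halves of the Weil representation with those of the two trivial representations. Takeda and Wood \cite{TW} did the same in residual characteristic $2$; see \cite{CL} for the effect on Langlands parameters. Heiermann and Wu \cite[Thm.~12.10]{HW} then matched all complex Bernstein components over $p$-adic fields. These proofs compare affine Hecke algebras one component at a time. They do not control congruences, because reduction modulo $\ell$ links different components. The Weil representation is available with more general coefficients \cite{Tri}, but the theta correspondence of \cite{GS1} does not come from an equivalence of categories. Already for $n=1$ it pairs a supercuspidal representation with the Steinberg representation.

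The purpose of this paper is to construct an equivalence over $\Zl$.

\begin{Thm*}
For every prime $\ell\nmid 2p$ there is a $\Zl$-linear equivalence of categories $\G_n(\Zl)\cong\SS_n(\Zl)$ which preserves depth.
\end{Thm*}

The prime $\ell$ need not be banal, and $p$ need not be large compared with $n$. The theorem gives an equivalence over every algebraically closed field of characteristic different from $2$ and $p$. It also gives bijections of irreducible representations that commute with reduction modulo $\ell$.

In positive depth the main tool is the Weil representation, used in the manner of Howe--Moy \cite{HM}, Yu \cite{Yu}, Waldspurger \cite{Wa} and Loke--Ma \cite{LM}. As in the work of Dat \cite{D2} and Dat--Fintzen \cite{DF} on linear groups, local equivalences are glued over the building. We remove one slope at a time and use only leading terms, so no tameness hypothesis is needed. In depth zero the key input is the theorem of Eteve \cite{E1,E2} and Zhu \cite{Z} that recovers the representations of a finite reductive group from its Hecke category. The comparison made there is in the spirit of the endoscopy for Hecke categories of \cite{LY} and \cite{DLYZ}. The paper is arranged as follows.

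\begin{itemize}
\item[\S1.] We fix notation and describe representations of bounded depth by coefficient systems.
\item[\S2.] We show that each category of positive depth is built from categories of smaller depth and from \emph{pure} categories. We match the pure categories by the Weil representation.
\item[\S3.] We describe both depth zero categories by Soergel bimodules. The two descriptions differ by the reversal of one tensor factor.
\item[\S4.] We prove the theorem and deduce the equality of decomposition numbers.
\end{itemize}

\section{Preliminaries}

Let $\varpi$ be a uniformizer of $k$, $\mathfrak p$ the maximal ideal and $\F$ the residue field, with $q$ elements. Fix a prime $\ell\nmid 2p$ and put $\Lambda=\Zl$. Unless stated otherwise, modules, categories and functors are $\Lambda$-linear, and we write $\G_n$ and $\SS_n$ for the categories over $\Lambda$. For $n=0$ there is no $V^-$, and both are the category of $\Lambda$-modules. Let $\psi:k\to\Lambda^\times$ be a character of conductor $\mathfrak p$.

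If $\CC_i$ is a direct factor of the category of smooth representations of $G_i$, then $\CC_1\otimes\CC_2$ is the category of smooth representations of $G_1\times G_2$ whose restriction to $G_i$ lies in $\CC_i$. It is the category of bilinear contravariant functors on pairs of finitely generated projective objects, so it depends only on the equivalence classes of the $\CC_i$. We extend $\otimes$ distributively to products.

\subsection{Buildings and open compact subgroups}

Let $V$ be a symplectic or quadratic space. A \emph{norm} $x$ on $V$ is a decreasing, left continuous filtration by lattices $V_{x,t}$, $t\in\mathbb R$, with $\varpi V_{x,t}=V_{x,t+1}$. It is \emph{self-dual} if
\[
\{v:(v,V_{x,t})\subseteq\mathfrak p\}=V_{x,(-t)+}\quad\text{for all }t.
\]
The self-dual norms form the building $\BB(V)$; see \cite{BS}. The graded space $\gr_xV$ is free over $\F[\varpi^{\pm1}]$ and carries a nondegenerate form. Isometries of graded spaces lift to isometries of normed spaces.

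Norms induce norms on spaces of linear maps. A bar denotes the leading term in the relevant degree, and a star denotes the adjoint. We write $\fa_{x,t}$ for the filtration of $\End V$, and $\fg_{x,t}$ for that of the Lie algebra $\fg$ of skew endomorphisms.

Put $G=G(V)=\Spt(V)$ if $V$ is symplectic, and $G=G(V)=\SO(V)$ if $V$ is quadratic of odd dimension. Let $G_x$ be the stabilizer of $x$. For $t>0$ or $t=0+$, let $G_{x,t}$ be the group of isometries in $1+\fa_{x,t}$. It is the image of $\fg_{x,t}$ under the Cayley transform $c(Y)=(1+Y/2)(1-Y/2)^{-1}$. Pro-$p$ subgroups lift uniquely to the metaplectic group, and we identify them with their lifts. Representations of groups containing the metaplectic kernel are always genuine.

Any two points of $\BB(V)$ are split by a common Witt basis $e_i,f_i$, $1\le i\le w$. The levels $t_i$ of the $e_i$ are coordinates on the corresponding apartment. The simplex
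\[
C=\{0\le t_1\le\dots\le t_w\le\tfrac12\}
\]
meets every $G$-orbit exactly once.

Fix a rational number $r\ge0$, and choose $\delta>0$ with $\frac12,\frac r2\in\delta\Z$. The hyperplanes $t_i\pm t_j\in\delta\Z$ ($i\ne j$) and $2t_i\in\delta\Z$ divide $\BB(V)$ into cells. We say that $y$ is \emph{near} $x$ if $x$ lies in the closure of the cell of $y$. Such $y$ form an open set, the \emph{star} of $x$. For $y$ near $x$ and $t\in\delta\Z$ we have
\[
G_y\subseteq G_x,\qquad \fa_{x,t+}\subseteq\fa_{y,t+}\subseteq\fa_{y,t}\subseteq\fa_{x,t}.
\]
Let $e_x$ be the idempotent that averages over $G_{x,r+}$. If $y$ lies on the segment $[x,z]$, the Iwahori factorization in the direction of the segment gives
\begin{equation}\label{E:segment}
G_{y,r+}=(G_{y,r+}\cap G_{x,r+})(G_{y,r+}\cap G_{z,r+}),\qquad e_xe_ye_z=e_xe_z.
\end{equation}

\subsection{The Weil representation}\label{S:Weil}

Let $\WW$ be a symplectic space. The $\Lambda$-valued Schwartz functions on a Lagrangian form a representation $\omega$ of the Heisenberg group and of $\Spt(\WW)$. We write $\rho(v)$ for the Heisenberg operator of $v\in\WW$. For a finite Heisenberg $p$-group, the group algebra with a given faithful central character is $\End_\Lambda(S)$ for a free module $S$, its \emph{Schr\"odinger module}.

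For $x\in\BB(\WW)$, let $S_x$ be the module of $\WW_{x,0+}$-fixed vectors in $\omega$. We use the following standard facts. The first can be read off in a Schr\"odinger model adapted to $x$; see \cite[Ch.~2]{MVW} and \cite{Wa}.

\begin{enumerate}
\item[(W1)] $S_x$ is the Schr\"odinger module of $\gr^0_x\WW$, and $\Sp(\WW)_{x,0+}$ acts trivially on it. The stabilizer of $x$ acts by the Weil representation of $\Sp(\gr_x^0\WW)$ times a genuine character $\varepsilon_x$.
\item[(W2)] Let $\eta$ be the quadratic character of $\F^\times$. If $y$ is near $x$ and $I=\WW_{y,0+}/\WW_{x,0+}$, then $S_y=S_x^I$ and $\varepsilon_y=\varepsilon_x\cdot\eta(\det_I)$ on the stabilizer of $y$ \cite[Thm.~2.4]{Ge}.
\item[(W3)] For a symplectic-orthogonal dual pair in $\Sp(\WW)$, the module $\omega$ is a representation of the product of the two linear groups if the quadratic space has even dimension. If the dimension is odd, it is a genuine representation of the metaplectic group times the orthogonal group \cite{Ku}. We use splittings defined by eighth roots of unity, so that they agree with the unique lifts on pro-$p$ subgroups.
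\end{enumerate}

\subsection{Depth and coefficient systems}

The category $\Rep(G)$ is the product of its subcategories of depth $r$, where $r$ runs over a discrete set of nonnegative rational numbers. The factor $\Rep^{\le r}(G)$ consists of the representations generated by their $G_{x,r+}$-fixed vectors, $x\in\BB(V)$; see \cite[II.5]{Vi} and \cite[Appendix]{D1}. The proof uses two facts of Moy and Prasad \cite{MP}: every nonzero representation contains an unrefined minimal type, and such types of different depths do not intertwine. Both concern only characters of pro-$p$ subgroups and their conjugates, so the proof also applies to the cover.

A \emph{system of level $r$} is a $G$-equivariant family of modules $N_x$, $x\in\BB(V)$, with $G_{x,r+}$ acting trivially on $N_x$, together with equivariant and transitive isomorphisms
\[
N_y\xrightarrow{\ \sim\ }e_yN_x\qquad(y\text{ near }x).
\]
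A system is determined by its restriction to $C$. Refining the cells does not change the category of systems, because a locally constant family on a convex set is constant.

The next lemma belongs to the theory of Schneider--Stuhler, Meyer--Solleveld, Wang and Lanard; see \cite{MS,La}. We prove the version we need. The proof also applies to a product of two of our groups.

\begin{Lem}\label{L:systems}
The functor $\pi\mapsto(e_x\pi)_x$ is an equivalence from $\Rep^{\le r}(G)$ to the category of systems of level $r$.
\end{Lem}

\begin{proof}
Given a system $N$, let $\pi_N$ be the colimit of the $N_x$ under the inclusions $N_y\subseteq N_x$, with structure maps $\iota_x$. The segment from $z$ to $x$ passes through finitely many cells. Composing inclusions and averaging projections along it gives a map $t(x,z):N_z\to N_x$. By \eqref{E:segment} we have $e_x\iota_z=\iota_x\,t(x,z)$. Hence $\iota_x$ maps $N_x$ onto $e_x\pi_N$.

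We claim that $t(x,z')=t(x,z)|_{N_{z'}}$ for $z'$ near $z$. It is enough to treat $z'$ very close to $z$. Choose points $z=y_0,\dots,y_d=x$ on $[z,x]$ so that each $[y_i,y_{i+1}]$ lies in the star of one of its endpoints, say $c_i$. Let $y_i'$ be the corresponding points of $[z',x]$. Then $y_i'$ is near $y_i$, and $[y_i',y_{i+1}']$ lies in the star of $c_i$.

Let $v\in N_{z'}$ and $v_i=t(y_i',z')v$. Put $K=G_{y'_{i+1},r+}\cap G_{x,r+}$, with averaging idempotent $e_K$. By \eqref{E:segment}, inside $N_{c_i}$ we have $v_{i+1}=e_{y'_{i+1}}v_i=e_Kv_i$. Since $K$ fixes $y_{i+1}$ and $v_{i+1}\in N_{y_{i+1}}$, this equals $e_Ke_{y_{i+1}}v_i$. The group $K$ fixes $[y_{i+1},x]$ and acts trivially on $N_x$, so
\[
t(x,y_{i+1})v_{i+1}=t(x,y_{i+1})e_{y_{i+1}}v_i=t(x,y_i)v_i.
\]
Comparing $i=0$ with $i=d$ proves the claim.

The maps $t(x,z)$ therefore define a retraction of $\iota_x$, and $N_x\cong e_x\pi_N$. If $N$ comes from $\pi\in\Rep^{\le r}(G)$, then $\pi_N\to\pi$ is surjective and its kernel is killed by all $e_x$. The kernel lies in the direct factor $\Rep^{\le r}(G)$, so it is zero.
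\end{proof}

Now let $r>0$. An element $X\in\fg_{x,-r}$ defines a character
\[
\psi_X(c(Y))=\psi(\tfrac12\tr XY)
\]
of the abelian group $G_{x,(r/2)+}/G_{x,r+}$. This identifies the dual of that group with $\fg_{x,-r}/\fg_{x,-r/2}$. The restriction of $\psi_X$ to $G_{x,r}$ depends only on $\bar X$, and we write $N_x[\bar X]$ for its eigenspace.

Let $2m(X)$ be the number of eigenvalues of $X$ of valuation $-r$. This is the rank of the invertible part of $\bar X$ in the Fitting decomposition of $\gr_xV$. Let $\Rep^{r,m}(G)$ be the category of those $\pi\in\Rep^{\le r}(G)$ for which $(e_x\pi)[\bar X]=0$ whenever $m(X)\ne m$.

\begin{Lem}\label{L:rank}
We have $\Rep^{\le r}(G)=\prod_m\Rep^{r,m}(G)$ and $\Rep^{r,0}(G)=\Rep^{<r}(G)$.
\end{Lem}

\begin{proof}
If $y$ is near $x$, then $N_y$ is the sum of the $N_x[\bar X]$ with $X\in\fg_{y,-r}$, and $G_{y,r}$ acts on such a summand by $\psi_X$. So every system decomposes according to $m(X)$, and Lemma \ref{L:systems} gives the first assertion.

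If $\bar X$ is nilpotent, it acts strictly on a self-dual flag in $\gr_xV$. Moving $x$ slightly in the direction of this flag gives a point $y$ with $X\in\fg_{y,(-r)+}$, and then $G_{y,r}$ fixes $N_x[\bar X]$. Conversely, a representation of depth less than $r$ is generated by the spaces $N_x[0]$.
\end{proof}

We use the same superscripts for $\G_n$ and $\SS_n$, and we call $\G_n^{r,n}$ and $\SS_n^{r,n}$ the \emph{pure} categories of depth $r$.

\section{Correspondences in positive depth}

Throughout this section $r>0$.

\subsection{Splitting off a pure factor}

\begin{Thm}\label{T:split}
Let $\CC$ stand for $\G$ or for $\SS$. For $1\le m\le n$ there is an equivalence
\[
\CC_n^{r,m}\cong\CC_{n-m}^{<r}\otimes\CC_m^{r,m}.
\]
\end{Thm}

Let $V$ be one of $W$, $V^+$, $V^-$. Let $\theta$ be an isometric involution of $V$, with $+1$ eigenspace $V_0$ and $-1$ eigenspace $V_1$, where $\dim V_1=2m$. Its fixed set in the building is $\BB^\theta=\BB(V_0)\times\BB(V_1)$. Let $H\subseteq G$ be the stabilizer of $V_1$. Write $\fg=\fh\oplus\fm$ and $\End V=\fa^+\oplus\fa^-$ for the decompositions into $+1$ and $-1$ eigenspaces of $\theta$.

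For $x\in\BB^\theta$, let $J_x$ and $K_x$ be the groups of isometries in
\[
1+\fa^+_{x,r}+\fa^-_{x,r/2}\qquad\text{and}\qquad 1+\fa^+_{x,r+}+\fa^-_{x,(r/2)+}.
\]
We have $H_xJ_x=H_xG_{x,r/2}$ and $H\cap J_x=H_{x,r}$. The Cayley transform identifies $J_x/K_x$ with $\gr^{r/2}_x\fm\times\gr^r_x\fh$, with product $(u,a)(u',a')=(u+u',a+a'+\frac12[u,u'])$.

Call $\bar X=\bar X_0+\bar X_1\in\gr^{-r}_x\fh$ \emph{good} if $\bar X_0$ is nilpotent on $\gr V_0$ and $\bar X_1$ is invertible on $\gr V_1$. A \emph{$\theta$-system} is an $H$-equivariant family of $H_xJ_x/K_x$-modules $N_x$, $x\in\BB^\theta$, on which $H_{x,r}$ acts through good characters. It comes with $H$-equivariant, transitive, $J_y$-linear isomorphisms $N_y\cong N_x^{K_y}$ for $y$ near $x$.

\begin{Lem}\label{L:Clifford}
The category $\Rep^{r,m}(G)$ is equivalent to the product, over the conjugacy classes of $\theta$, of the categories of $\theta$-systems.
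\end{Lem}

\begin{proof}
Fix $x$, and let $X\in\fg_{x,-r}/\fg_{x,-r/2}$ satisfy $m(X)=m$. Say that $X$ is \emph{adapted} to $\theta$ if $\theta$ fixes $x$ and $X$, and $\bar X$ is good for $\theta$.

Such a $\theta$ exists. Choose a representative $X$, and write $r=a/b$ with $b$ even. The projector onto the generalized eigenspaces of valuation $-r$ is a limit of integral polynomials in $\varpi^aX^b\in\fa_{x,0}$. It is therefore self-adjoint and preserves $x$.

The involution $\theta$ is unique up to $G_{x,r/2}$-conjugacy. Indeed, if $\theta'$ is another one, then $\theta'\theta\in G_{x,0+}$. Its square root $g$ in this pro-$p$ group fixes $X$, conjugates $\theta$ to $\theta'$, and is inverted by $\theta$. Thus $g=c(u)$ with $u\in\fm$. Since $\bar X$ is good, $\operatorname{ad}\bar X$ is injective on $\gr\fm$. So if $u$ has exact degree $t$, then $gXg^{-1}-X$ has exact degree $t-r$. This forces $t\ge r/2$.

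The stabilizer in $G_x$ of the $G_{x,r/2}$-class of $\theta$ is $H_xJ_x$. For a $G_x/G_{x,r+}$-module $N$ involving only characters with $m(X)=m$, let $N_\theta$ be the sum of the eigenspaces of the $X$ adapted to $\theta$. Equivalently, $N_\theta$ is the good part of $N^{K_x}$. Then $N$ is the direct sum of the $N_\theta$, with $\theta$ taken modulo $G_{x,r/2}$. By Clifford theory, $N\mapsto(N_\theta)_\theta$ is an equivalence onto the category of $G_x$-equivariant families of good $H_xJ_x/K_x$-modules, indexed by the $\theta$ fixing $x$.

Let $y$ be near $x$. If $\theta$ fixes $y$, then it fixes $x$, and $K_x\subseteq K_y$. An element of $\fh_{y,-r}$ is good at $x$ if and only if it is good at $y$, since goodness is a condition on eigenvalues. Hence $(e_yN)_\theta=(N_\theta)^{K_y}$ as submodules of $N$. The local equivalences thus commute with the transition functors over $C$, and Lemma \ref{L:systems} completes the proof.
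\end{proof}

Now fix $\theta$. In the symplectic case put $V_{00}=0$. In the quadratic case let $V_{00}$ be the line for which $V_{00}\oplus V_1$ has trivial discriminant. Put $V'=V_{00}\oplus V_1$, and denote by $G',\theta',H',J',K'$ the objects attached to this decomposition.

Put $G_0=G(V_0)$. In the symplectic case $H$ is the quotient of $G_0\times H'$ by the diagonal copy of the metaplectic kernel. In the quadratic case $H'\cong\OO(V_1)$ and $H\cong G_0\times H'$, where $h\in\OO(V_1)$ acts on $V_0$ and on $V_{00}$ by the scalar $\det h$.

The following lemma exchanges the Heisenberg groups coming from $J$ and $J'$. We take all the modules from one Weil representation over $k$, which makes them compatible without any choice of signs.

\begin{Lem}\label{L:Heis}
For $x\in\BB^\theta$ and good $\bar X$, there are $J_x/K_x\times J'_x/K'_x$-modules $S_{x,\bar X}$ with the following properties.
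\begin{enumerate}
\item $S_{x,\bar X}$ is the Schr\"odinger module for the central character $\psi_X\otimes\psi_{X_1}^{-1}$.
\item The family is $H$-equivariant, and $H_{x,0+}$ acts trivially on $S_{x,\bar X}$.
\item If $y$ is near $x$ and $X\in\fh_{y,-r}$, then $S_{y,\bar X}$ is identified with the $K_y\times K_y'$-invariants of $S_{x,\bar X}$. These identifications are $J_y\times J'_y$-linear, $H$-equivariant and transitive.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $U$ be the sum of $V_0$ and of $V_{00}$ with its form negated. A lift $X_1$ of $\bar X_1$ defines a nondegenerate form $\beta_{X_1}(v,v')=(v,X_1v')$ on $V_1$, of the opposite symmetry. The norm $x$, shifted by $r/2$, is self-dual for it. If $X_1'$ is another lift, then $a=(X_1^{-1}X_1')^{1/2}\in1+\fa_{x,0+}$ is an isometry from $\beta_{X_1'}$ to $\beta_{X_1}$.

Fix once and for all a space $Z$ in each isometry class that arises. In the pair $(U,Z)$ the quadratic space has even dimension. By (W3), the Weil representation $\omega_Z$ of $\Hom(U,Z)$ is a linear representation of the two isometry groups.

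A \emph{frame} for $(x,\bar X)$ is an isometry $f:(V_1,\beta_{X_1})\to Z$ for some lift $X_1$. Let $S_f$ be the module of vectors in $\omega_Z$ fixed by $f\circ\Hom(U,V_1)_{x,(r/2)+}$. By (W1) it is the Schr\"odinger module of $\gr_x^{r/2}\Hom(U,V_1)$ for the form
\[
b_1(u,u')=\tr(u^*\bar X_1u').
\]
Any two frames are related by $f'=gfa$, with $g$ an isometry of $Z$ and $a\in1+\fa_{x,0+}$. Here $g$ is unique up to an isometry that is trivial on $\gr Z$, and such an isometry acts trivially on $S_f$ by (W1). So the operators $\omega_Z(g)$ identify the $S_f$ transitively and respect the Heisenberg action. Let $S_{x,\bar X}$ be the resulting module.

An element $h\in H$ acts on $U$ and $V_1$, by $h_U$ and $h_1$ say. We let it act by $\omega_Z(h_U):S_f\to S_{fh_1^{-1}}$. This gives (2), again by (W1). In the situation of (3), every frame at $x$ is a frame at $y$, and $\fa_{x,0+}\subseteq\fa_{y,0+}$. The inclusions of fixed spaces in $\omega_Z$ therefore give well-defined, equivariant, transitive inclusions $S_{y,\bar X}\subseteq S_{x,\bar X}$.

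It remains to define the actions of $J_x$ and $J_x'$. Identify $\fm$ with $\Hom(V_0,V_1)$ by $u\mapsto u-u^*$. The commutator form on $J_x/K_x$ attached to $\psi_X$ is
\[
b(u,u')=\tr\big(u^*(\bar X_1u'-u'\bar X_0)\big)=b_1(u,(1-\nu)u'),\qquad \nu(u)=\bar X_1^{-1}u\bar X_0.
\]
The operator $\nu$ is nilpotent. It is self-adjoint for $b_1$, because both forms are alternating. So $(1-\nu)^{1/2}$, defined by the binomial series, is an isometry from $b$ to $b_1$. We let $J_x$ act through it. This isometry commutes with $H$. It also preserves the filtration defined by $y$ and induces the corresponding isometry at $y$.

The commutator form on $J_x'/K_x'$ attached to $\psi_{X_1}^{-1}$ is the restriction of $b_1$ to the other summand of $\gr_x^{r/2}\Hom(U,V_1)$. We let $J_x'$ act through that summand. Properties (1) and (3) follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:split}]
Let $N'$ be a $(1,\theta')$-system for $G_0\times G'$, where a character is called good if $\bar X_0$ is nilpotent and $\bar X_1$ is invertible. It is indexed by $\BB(V_0)\times\BB(V_1)=\BB^\theta$. Put
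\[
N_x=\bigoplus_{\bar X\text{ good}}\big(S_{x,\bar X}\otimes N'_x[\bar X]\big)_{J'_x}.
\]
Let $H$ act diagonally, and let $J_x$ act on the first factor. By Lemma \ref{L:Heis}(2) the two actions agree on $H_{x,r}$, so $N_x$ is a good $H_xJ_x/K_x$-module. By Lemma \ref{L:Heis}(1) this construction is an equivalence at each $x$, with inverse
\[
N_x'=\bigoplus_{\bar X\text{ good}}\Hom_{J_x}\big(S_{x,\bar X},N_x[\bar X]\big).
\]

Let $y$ be near $x$. The inclusions $S_{y,\bar X}\subseteq S_{x,\bar X}$ and $N'_y\subseteq N'_x$ induce transitive maps $N_y\to N_x^{K_y}$. These are bijective. Indeed, only $X\in\fh_{y,-r}$ contribute to either side. For such an $X$ write $S_{x,\bar X}=S\otimes S'$ and $N'_x[\bar X]=S'^\vee\otimes E$, where $S$ and $S'$ are the two Schr\"odinger modules. The map is then the identity of $S^{K_y}\otimes E$. Thus $N'\mapsto N$ is an equivalence onto the category of $\theta$-systems.

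Finally let $\theta$ vary, and in the quadratic case let $V$ vary as well. In the symplectic case there is one class of $\theta$. In the quadratic case the classes correspond to the pairs $(V_0,V_1)$ whose sum has trivial discriminant. The choice of $V_1$ is the choice of a class of pairs $(V',\theta')$. For each $V_1$, the possible $V_0$ are scalar multiples of the spaces $V^\pm$ of dimension $2(n-m)+1$, each occurring once. Scaling does not change the group, its building or its filtrations. The theorem now follows from Lemma \ref{L:Clifford}, applied to $G$ and to the second factor of $G_0\times G'$, and Lemma \ref{L:rank}, applied to $G_0$.
\end{proof}

\subsection{The pure categories}

\begin{Thm}\label{T:pure}
There is an equivalence $\G_n^{r,n}\cong\SS_n^{r,n}$.
\end{Thm}

In this subsection $V$ is $V^+$ or $V^-$. We put $G=\Spt(W)$ and $G'=\SO(V)$, with Lie algebras $\fg$ and $\fg'$. Let $\omega$ be the Weil representation of $\WW=\Hom(W,V)$, with the form $\tr(u^*v)$. For $v\in\WW$ we have $v^*v\in\fg$ and $vv^*\in\fg'$.

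Let $O$ be the set of $v$ for which all eigenvalues of $v^*v$ have valuation $-r$. A pair $(x,y)\in\BB(W)\times\BB(V)$ gives a self-dual norm on $\WW$. Put
\[
A=A_{x,y}=\WW_{(x,y),r/2},\qquad A^\perp=\WW_{(x,y),(-r/2)+},\qquad O_{x,y}=O\cap\WW_{(x,y),-r/2}.
\]
The set $O_{x,y}$ consists of the $v\in\WW_{(x,y),-r/2}$ with $\bar v^*\bar v$ invertible. It is a union of cosets of $A^\perp$.

\begin{Lem}\label{L:norms}
Let $v\in O$.
\begin{enumerate}
\item Given $y$, there is an $x$ with $v\in O_{x,y}$ if and only if $vv^*\in\fg'_{y,-r}$. It is unique, and $W_{x,t}=v^{-1}(V_{y,t-r/2})$.
\item Given $x$, there is a $y$ with $v\in O_{x,y}$ if and only if $v^*v\in\fg_{x,-r}$. It is unique.
\end{enumerate}
\end{Lem}

\begin{proof}
The conditions are clearly necessary. If $v\in O_{x,y}$, then $\bar v$ is injective, which gives the formula for $x$.

Suppose $vv^*\in\fg'_{y,-r}$. The spectral projector used in Lemma \ref{L:Clifford} shows that $y$ is split by $V=v(W)\oplus v(W)^\perp$. On $v(W)$, the map $vv^*$ shifts the filtration by exactly $-r$. It follows that the formula in (1) defines a self-dual norm. This splitting also shows that $y$ is determined by $x$ and $v$, since a line has only one self-dual norm.

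If $v^*v\in\fg_{x,-r}$, then the shifted image of $x$ is self-dual on $v(W)$. Its sum with the norm on the line is the required $y$.
\end{proof}

For $v\in O_{x,y}$ put $M_{x,y}[\bar v]=\rho(v)\,\omega^A$. This is an eigenspace of $A$. It is the sum of the $\rho(u)S_{(x,y)}$ over $u\in v+A^\perp$. If $g$ lies in $G_{x,r}$ or $G'_{y,r}$, then $gu-u\in A$, and (W1) shows that $g$ acts on $\rho(u)S_{(x,y)}$ by the scalar $\psi(\pm\frac12\langle gu-u,u\rangle)$. Hence
\begin{equation}\label{E:moment}
G_{x,r}\times G'_{y,r}\text{ acts on }M_{x,y}[\bar v]\text{ by }\psi_{\mu(v)}\otimes\psi_{\mu'(v)},
\end{equation}
where $\mu(v)=\pm v^*v$ and $\mu'(v)=\pm vv^*$. The signs are fixed and play no role.

Let $e$ and $e'$ be the idempotents of these two characters. Put $B=\Lambda[G_{x,0+}/G_{x,r+}]e$ and $B'=\Lambda[G'_{y,0+}/G'_{y,r+}]e'$.

\begin{Lem}\label{L:Morita}
The module $M=M_{x,y}[\bar v]$ is a progenerator over $B$ and over $B'$, and each algebra is the commutant of the other.
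\end{Lem}

\begin{proof}
The algebras $B$ and $B'$ are products of matrix algebras over $\Lambda$, since they are factors of group algebras of finite $p$-groups. Their ranks are $D=[G_{x,0+}:G_{x,r}]$ and $D'=[G'_{y,0+}:G'_{y,r}]$. As $M$ is free of finite rank, it suffices to prove the lemma over $\Ql$.

The map $\bar v$ embeds $\gr W$ as a nondegenerate subspace of corank one. This gives exact sequences
\[
0\to\gr^t\fg'\xrightarrow{\ Y\mapsto Y\bar v\ }\gr^{t-r/2}\WW\xrightarrow{\ u\mapsto u^*\bar v+\bar v^*u\ }\gr^{t-r}\fg\to0.
\]
Let $E=(v+A^\perp)/A$. Taking the product over $0<t<r$, and using the duality between $\gr^t\fg$ and $\gr^{-t}\fg$, we obtain $|E|=DD'$. The maps $Y\mapsto Y\bar v$ and $Y\mapsto\bar vY$ are injective on $\gr\fg'$ and $\gr\fg$. So each of $G'_{y,0+}/G'_{y,r}$ and $G_{x,0+}/G_{x,r}$ acts freely on $E$.

Let $\sigma$ be the parity operator on $\omega$. The operators $\rho(u)\sigma\rho(u)^{-1}=\rho(2u)\sigma$, $u\in E$, form a basis of $\End M$, because $\omega^A$ is the Schr\"odinger module of $A^\perp/A$. Both groups permute this basis as they permute $E$.

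An element of $G_{x,0+}\smallsetminus G_{x,r}$ therefore has trace zero on $\End M$, and hence on $M$. So the character of $M$ is proportional to that of the regular $B$-module, and $B$ acts faithfully. The commutant of $B'$ has rank $|E|/D'=D$, so it equals $B$. The same argument applies with the two groups exchanged.
\end{proof}

Let $M_{x,y}$ be the sum of the $M_{x,y}[\bar v]$. Inside $\omega$, put
\[
Q_x=\sum_yM_{x,y},\qquad Q^y=\sum_xM_{x,y},\qquad Q=\sum_{x,y}M_{x,y}.
\]

\begin{Lem}\label{L:Q}
The first two sums are direct. Moreover $Q^{G_{x,r+}}=Q_x$ and $Q^{G'_{y,r+}}=Q^y$.
\end{Lem}

\begin{proof}
We treat $Q^y$; the other case is the same, using Lemma \ref{L:norms}(2).

Suppose that the projection of $\omega$ onto the eigenspace $M_{x,y}[\bar v]$ is nonzero on $M_{z,y}[\bar w]$. Then the two characters agree on $A_{x,y}\cap A_{z,y}$, so $v+A_{x,y}^\perp$ meets $w+A_{z,y}^\perp$. By Lemma \ref{L:norms}, $x=z$. This proves directness.

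Next we show that $Q^{y'}=(Q^y)^{G'_{y',r+}}$ for $y'$ close enough to $y$. Let $v\in O_{x',y'}$. Then $vv^*\in\fg'_{y',-r}\subseteq\fg'_{y,-r}$, so $v\in O_{x,y}$ for a unique $x$. The norms $x$ and $x'$ are pulled back from $y$ and $y'$ by $v$, and the jumps of the norm $(x,y)$ lie in a discrete set depending only on $y$. So if $y'$ is close enough to $y$, independently of $v$, we have $A_{x',y'}\subseteq A_{x,y}$ and $O_{x',y'}\subseteq O_{x,y}$.

Thus $M_{x',y'}[\bar v]$ is the sum of the $M_{x,y}[\bar u]$ over $u\in v+A_{x',y'}^\perp$. By Lemma \ref{L:norms}, $Q^{y'}$ is the sum of all the $M_{x,y}[\bar u]$ with $uu^*\in\fg'_{y',-r}$. By \eqref{E:moment} this sum is $(Q^y)^{G'_{y',r+}}$.

It follows that $(Q^y)_y$ is a system of level $r$. Its colimit maps onto $Q$, and Lemma \ref{L:systems} gives $Q^{G'_{y,r+}}=Q^y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:pure}]
Now let $Q$ be the direct sum of the modules constructed for $V^+$ and $V^-$. Let $\HH$ be the genuine Hecke algebra of $G$, and $\HH'$ the sum of the Hecke algebras of $\SO(V^\pm)$. Fix $v\in O_{x,y}$, with $e,e',B,B',M$ as above.

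By Lemma \ref{L:Q}, $eQ$ is the direct sum of the $M_{x,y_1}[\bar v_1]$ over the triples $(V_1,y_1,\bar v_1)$ with $V_1\in\{V^+,V^-\}$ and $\bar v_1^*\bar v_1=\bar v^*\bar v$. After multiplying $v_1$ on the right by an element of $1+\fa_{x,0+}$, we may assume $v_1^*v_1=v^*v$. The discriminant then determines the line orthogonal to the image, so $V_1=V$. By Witt's theorem $v_1\in G'v$. The triples thus form one $G'$-orbit, with stabilizer $G'_{y,0+}$.

Likewise $e'Q$ is the direct sum over the pairs $(x_1,\bar v_1)$ with $\bar v_1\bar v_1^*=\bar v\bar v^*$. For such a pair, $\bar v^{-1}\bar v_1$ is an isometry $\gr_{x_1}W\to\gr_xW$, and it lifts to $\Sp(W)$. The pairs thus form one orbit, with stabilizer $G_{x,0+}$ in $\Sp(W)$. We conclude that
\[
eQ=\HH'e'\otimes_{B'}M,\qquad e'Q=\HH e\otimes_BM.
\]

By Lemma \ref{L:Morita}, $e'Q$ is finitely generated and projective, and $\HH e$ is a summand of a multiple of it. The action of $\HH'$ gives an isomorphism
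\[
\HH'e'\xrightarrow{\ \sim\ }\Hom_B(M,\HH'e'\otimes_{B'}M)=\Hom_G(e'Q,Q).
\]
Hence $\Hom_G(e_1'Q,e_2'Q)=e_2'\HH'e_1'$, compatibly with composition.

Every $X\in\fg_{x,-r}$ with $m(X)=n$ has the form $\mu(v)$ for one of the spaces $V^\pm$. Every $X'\in\fg'_{y,-r}$ with $m(X')=n$ has the form $\mu'(v)$. So by Lemma \ref{L:norms}, the idempotents of all such characters occur as $e$ and $e'$. The $e'Q$ are therefore projective generators of $\G_n^{r,n}$, and the $\HH'e'$ are projective generators of $\SS_n^{r,n}$. Inversion in $G'$ permutes the $e'$ and exchanges left and right modules. The two categories are thus equivalent.
\end{proof}

\section{Correspondences in depth zero}

\subsection{Soergel bimodules and their traces}

Let $d$ be the prime-to-$\ell$ part of $\prod_{j\le n}(q^{2j}-1)$. A \emph{color} is a $\Lambda^\times$-valued character, of order dividing $d$, of the tame fundamental group of $\mathbb G_m$ over $\overline\F$. We write $1$ for the trivial color and $\eta$ for the color of order two. For a torus $\mathbb G_m^j$, $j\le n$, put
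\[
R=\Lambda\otimes_{\Z_\ell}\Z_\ell[[\Z_\ell(1)^j]].
\]
This is a local domain. Signed permutations act on $R$ and on sequences $\chi=(\chi_1,\dots,\chi_j)$ of colors. So does the Frobenius $F$, through multiplication by $q$ on the fundamental group.

For a signed permutation $w$, let $R_w$ be the bimodule $R$ with right action twisted by $w$. Let $s$ be a transposition or the inversion of one coordinate. The ideal $I_s$ generated by the elements $f-s(f)$ is principal and prime, because $\ell$ is odd. Put
\[
B_s=R\times_{R/I_s}R_s.
\]

We define $2$-categories whose objects are the sequences $\chi$. Each has generating $1$-morphisms between $\chi$ and $s\chi$ for certain reflections $s$.
\begin{itemize}
\item In $\sS_j$ we use the adjacent transpositions. The generator is $B_s$ if the two colors exchanged are equal, and $R_s$ otherwise.
\item For $\Sigma\subseteq\{1,\eta\}$, the $2$-category $\sS_j^{\leftarrow}(\Sigma)$ also uses the inversion $s$ of the first coordinate. The generator is $B_s$ if $\chi_1\in\Sigma$, and $R_s$ otherwise.
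\item $\sS_j^{\rightarrow}(\Sigma)$ is defined in the same way with the last coordinate.
\end{itemize}
In each case $\sS(\chi,\chi')$ is a full subcategory of $R$-bimodules. Its objects are the summands of finite sums of tensor products of generators along paths from $\chi$ to $\chi'$. We write $\sS\boxtimes\sS'$ for the $2$-category obtained by using the generators of $\sS$ and $\sS'$ on disjoint sets of coordinates.

Let $\sS$ be a $2$-category with an action of $F$, and write $*$ for composition. The category $\Tr\sS$ has as objects the pairs $(\chi,X)$ with $X\in\sS(\chi,F\chi)$. Its morphisms are given by the coend
\begin{equation}\label{E:coend}
\Hom\big((\chi,X),(\chi',Y)\big)=\int^{Z\in\sS(\chi',\chi)}\Hom(Z*X,\,Y*FZ).
\end{equation}
A \emph{module} over a category is a contravariant functor to $\Lambda$-modules. A functor is a \emph{Morita equivalence} if it induces an equivalence of categories of modules.

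\subsection{Finite classical groups}

Let $L$ be a product of split groups $\GL_j$, $\Sp_{2j}$, $\SO_{2j+1}$ and $\OO_{2j}$ over $\F$, of total rank at most $n$. We use the standard pinnings, with Borel subgroup $TU$. Write $L=L^\circ\rtimes\Gamma$, where $\Gamma$ preserves the pinning.

Let $\Rep L$ be the product over $\gamma\in\Gamma$ of the categories of representations of the finite groups $L^{\gamma F}$. For example, $\Rep\OO_{2j}$ consists of the representations of both the split and the non-split finite orthogonal group.

Let $\sS(L)$ be the $\boxtimes$-product of the $2$-categories attached to the factors. To $\GL_j$ we attach $\sS_j$. To the other factors we attach $\sS_j^{\leftarrow}(\Sigma)$ or $\sS_j^{\rightarrow}(\Sigma)$, according to the numbering of the coordinates, with
\begin{equation}\label{E:Sigma}
\Sigma=\{1\}\text{ for }\Sp_{2j},\qquad\Sigma=\{1,\eta\}\text{ for }\SO_{2j+1},\qquad\Sigma=\emptyset\text{ for }\OO_{2j}.
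\end{equation}

\begin{Thm}\label{T:finite}
There is a fully faithful functor $\Tr\sS(L)\to\Rep L$ whose image is a generating family of finitely generated projective objects. Under these functors:
\begin{enumerate}
\item the inclusion $\sS(L')\subseteq\sS(L)$, for a standard Levi subgroup $L'$, corresponds to Harish-Chandra induction;
\item completed external products correspond to external tensor products;
\item multiplying the colors of a factor $\GL_j$ by $\eta$ corresponds to twisting by $\eta\circ\det$.
\end{enumerate}
These identifications are transitive and compatible with one another.
\end{Thm}

We first recall the results we need on the free monodromic Hecke category of a connected reductive group $L$ over $\F$. We use the construction of \cite{E1}, with coefficients in $\Lambda$. It is the category of complexes on $U\backslash L/U$ generated by the objects $\Delta_w=\Delta_{w,\chi}$. Here $\Delta_{w,\chi}$ is the extension by zero, from the Bruhat cell of $w$, of the universal local system with stalk $R$ and residual monodromy $\chi$. We place it in degree $-l(w)$, where $l$ is the length. Let $\nabla_w$ be the corresponding direct image. Convolution is normalized so that the $\Delta_{1,\chi}$ are units.

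\begin{enumerate}
\item[(H1)] $\RHom(\Delta_{w,\chi},\nabla_{w',\chi'})$ is $R$ if $(w,\chi)=(w',\chi')$, and is zero otherwise. We have $\Delta_w*\Delta_{w'}\cong\Delta_{ww'}$ when lengths add, and $\nabla_{w^{-1}}$ is inverse to $\Delta_w$.
\item[(H2)] Let $s$ be the reflection in a simple root $\alpha$. If $\chi\circ\check\alpha\ne1$, then $\Delta_s\cong\nabla_s$, and we call this object $T_s$. If $\chi\circ\check\alpha=1$, there is an indecomposable object $T_s$ with triangles
\[
\Delta_s\to T_s\to\Delta_1,\qquad\nabla_1\to T_s\to\nabla_s.
\]
The summands of sums of products of the $T_s$ are the \emph{tilting sheaves}. They have $\Delta$-filtrations and $\nabla$-filtrations, they have tilting duals, and they generate the Hecke category.
\end{enumerate}
This theory goes back to \cite{BY}; see \cite{BR}, \cite{E1}, \cite{E2} and \cite[\S4]{Z}. We write $\sT(L)$ for the $2$-category of tilting sheaves.

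View an object $X$ as an equivariant complex on $L/U\times L/U$. Let $\ch(X)$ be the compactly supported cohomology of its restriction to the graph of $F$, shifted by $2\dim T$. The map $(u,u')\mapsto(u',Fu)$ gives isomorphisms $\ch(Z*X)\cong\ch(X*FZ)$.

\begin{enumerate}
\item[(H3)] For tilting $X$, the complexes $\ch(X)$ are finitely generated projective $\Lambda[L^F]$-modules in degree zero, and they generate the derived category \cite{E2}, \cite[\S4.4]{Z}.
\item[(H4)] The functor $\ch$ induces an equivalence from the categorical trace of $F$ on the ind-completed Hecke category to the derived category of $\Lambda[L^F]$-modules \cite[\S6]{E1}; see also \cite[Thm.~4.97]{Z}.
\end{enumerate}

The Hecke category is a direct sum over Weyl orbits of $\chi$, and only the $F$-stable orbits contribute to the trace. For our groups such orbits consist of sequences of colors, so we keep only those sequences.

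\begin{proof}[Proof of Theorem \ref{T:finite}]
If $L$ is disconnected, we add to the generators of $\sT(L)$ the invertible objects $\Delta_\gamma$, $\gamma\in\Gamma$. Then (H1) and (H2) still hold. In all cases we define $\ch$ by pulling back and then pushing forward with compact supports along
\[
U\backslash L/U\longleftarrow L/_FU\longrightarrow L/_FL,
\]
with the same shift. Here $/_F$ is the quotient stack for $F$-twisted conjugation. The sheaves on $L/_FL$ form $\Rep L$, by Lang's theorem.

\smallskip\noindent\emph{Step 1: $\ch$ gives a fully faithful functor on $\Tr\sT(L)$.}
A morphism $Z*X\to Y*FZ$ induces a map
\[
\ch(X)\to\ch(Z^\vee*Y*FZ)\cong\ch(Y*FZ*FZ^\vee)\to\ch(Y).
\]
This defines the functor.

Suppose first that $L$ is connected, with a possibly non-split Frobenius. By (H1) and (H2) the complexes $\RHom$ between tilting sheaves lie in degree zero. So the ind-completed Hecke category is the derived category of modules over $\sT(L)$, and it is rigid. For a rigid category, the trace functor followed by its right adjoint sends $Y$ to the homotopy coend of $Z^\vee*Y*FZ$; compare \cite{GHW}. By (H4), $\RHom(\ch X,\ch Y)$ is therefore the homotopy coend of the modules $\Hom(Z*X,Y*FZ)$. Its cohomology in degree zero is \eqref{E:coend}.

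In general, let $X$ and $Y$ lie on the component $L^\circ\gamma_0$. The coend splits according to the component $\gamma$ of $Z$. By the connected case, applied to $\gamma_0F$, it is the sum over $\gamma\in\Gamma$ of the modules $\Hom(\ch^\circ X,{}^\gamma\!\ch^\circ Y)$, where $\ch^\circ$ is the functor for $L^\circ$. Since $\ch$ is induced from $\ch^\circ$, this sum is $\Hom(\ch X,\ch Y)$. For objects on different components both sides vanish. The image generates by (H3).

\smallskip\noindent\emph{Step 2: a functor to bimodules.}
We use the Whittaker form of Soergel's functor, as in \cite{BY}. Consider the complexes on $L/U$ that are free monodromic on the right and $(\Gamma U^-,\psi)$-equivariant on the left. Here $\psi$ is the generic Artin--Schreier sheaf given by the pinning. Such a complex vanishes off the open cell, and restriction to $T$ is an equivalence. Let $\cW_\chi$ be the object that restricts to the universal local system. Then $\RHom(\cW_\chi,\cW_{\chi'})$ is $R$ for $\chi=\chi'$, and is zero otherwise.

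For a simple reflection $s$, the restriction of $\cW_\chi*\Delta_s$ to $T$ is the universal local system for $s\chi$, tensored over $R$ with
\[
R\Gamma_c(\mathbb G_m,\psi\otimes\mathcal K)[1],
\]
where $\mathcal K$ is a tame $R$-local system of rank one. This complex is perfect. Modulo the maximal ideal it is the cohomology of a Gauss sum, which is one-dimensional and lies in degree zero. So it is free of rank one. Hence $\cW_\chi*\Delta_s\cong\cW_{s\chi}$, with the action of $R$ twisted by $s$. The same is clear for $\Delta_\gamma$.

It follows that, for $X\in\sT(\chi,\chi')$, the object $\cW_\chi*X$ is a finite sum of copies of $\cW_{\chi'}$. Thus
\[
\VV(X)=\Hom(\cW_{\chi'},\cW_\chi*X)
\]
takes convolution to the tensor product of bimodules, and $\Delta$-filtrations to filtrations by the $R_w$. It commutes with $F$, because $\psi$ is defined over $\F$ and the $\cW_\chi$ are rigidified at $1\in T$.

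\smallskip\noindent\emph{Step 3: $\VV$ is an equivalence $\sT(L)\cong\sS(L)$.}
By duality, it suffices to check full faithfulness on $\Hom(X,\Delta_1)$. The sheaf $X$ has a quotient $X_1$ that is a sum of copies of $\Delta_1$, with kernel filtered by objects $\Delta_w$, $w\ne1$. For such $w$ we have $\Hom(\Delta_w,\Delta_1)=0$. We also have $\Hom(R_w,R)=0$, since $w$ acts nontrivially on the domain $R$. So on both sides we may replace $X$ by $X_1$, where the assertion is clear.

Suppose $\chi\circ\check\alpha=1$. The two triangles of (H2) embed $\VV(T_s)$ in $R\oplus R_s$, with both projections surjective. So $\VV(T_s)\cong R\times_{R/I}R_s$, where the ideal $I$ is the image of $\VV(\nabla_1)$ and is therefore principal. The ideal $I$ contains $I_s$, because $R/I\cong R_s/I$ as bimodules. It is proper, because $T_s$ is indecomposable. As $I_s$ is a nonzero principal prime ideal, $I=I_s$. Thus $\VV(T_s)\cong B_s$.

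The end coroot is a coordinate cocharacter for $\Sp_{2j}$, and twice one for $\SO_{2j+1}$. For $\OO_{2j}$ the inversion of the end coordinate is $\gamma$, and the last simple reflection is the $\gamma$-conjugate of a transposition. So the generators of $\sT(L)$ give the $2$-categories listed in \eqref{E:Sigma}.

\smallskip\noindent\emph{Step 4: compatibilities.}
Let $P$ be the standard parabolic subgroup with Levi factor $L'$. Pull-back to $P$ followed by extension by zero is a $2$-functor $\iota:\sT(L')\to\sT(L)$. The correspondence defining $\ch\circ\,\iota$ factors through $L'/_FL'\leftarrow P/_FP\to L/_FL$. So $\ch\circ\,\iota$ is $\ch$ followed by Harish-Chandra induction.

Restriction to $P/U$ takes $\cW_\chi$ to the object $\cW_\chi$ for $L'$, and it takes convolution with $\iota X$ to convolution with $X$. So $\VV\circ\iota\cong\VV$. This proves (1).

Part (2) is the K\"unneth formula for $\ch$ and for $\VV$. For (3), tensor all sheaves, including the $\cW_\chi$, with the pull-back of the quadratic Kummer sheaf by $\det$. This sheaf is multiplicative, and it descends to the character $\eta\circ\det$ on $L/_FL$.

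Each of these isomorphisms is a base change, K\"unneth or projection formula isomorphism. The underlying diagrams of stacks commute with the map $(u,u')\mapsto(u',Fu)$ and are transitive in $L'$. So the isomorphisms extend to the traces and satisfy the stated compatibilities.
\end{proof}

\subsection{The depth zero categories}

Put
\[
\cA=\bigsqcup_j\Tr\sS_j,\qquad\cL(\Sigma)=\bigsqcup_j\Tr\sS^{\leftarrow}_j(\Sigma),\qquad\cR(\Sigma)=\bigsqcup_j\Tr\sS_j^{\rightarrow}(\Sigma).
\]
These are graded by $j$, and we only use total degree at most $n$. Concatenation of coordinates makes $\cA$ a monoidal category, $\cL(\Sigma)$ a right $\cA$-module category, and $\cR(\Sigma)$ a left one.

Let $\DD_n(\Sigma,\Sigma')$ be the category of \emph{balanced functors}. Such a functor is a module $\Phi$ over the degree $n$ part of $\cL(\Sigma)\otimes\cR(\Sigma')$, together with natural isomorphisms
\[
\Phi(X\cdot Z,Y)\cong\Phi(X,Z\cdot Y)\qquad(Z\in\cA)
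\]
that are compatible with the unit and the product of $\cA$.

\begin{Lem}\label{L:model}
The depth zero categories are
\[
\G_n^{\le0}\cong\DD_n(\{\eta\},\{1\}),\qquad\SS_n^{\le0}\cong\DD_n(\{1,\eta\},\emptyset).
\]
\end{Lem}

\begin{proof}
We apply Lemma \ref{L:systems} with $r=0$. The groups $G_x$ and $G_{x,0+}$ are constant on the faces of $C$. For $W$ and $V^+$ the faces are indexed by the sequences $(a,j_1,\dots,j_h,b)$ with sum $n$, where $a,b\ge0$ and $j_i>0$. Here $a$ coordinates equal $0$, $b$ coordinates equal $\frac12$, and the $j_i$ are the multiplicities of the other values.

A system amounts to the following data: a module at each vertex $(a,b)$, and an isomorphism between the two restrictions to each edge $(a,j,b)$, subject to the cocycle condition on each triangle $(a,j,j',b)$.

For $V^\pm$, identify $\SO(V)$ with $\OO(V)/\{\pm1\}$. Represent an element of $G_x$ by the isometry that has determinant $1$ on the odd-dimensional space $\gr^0_xV$. Then
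\[
G_x/G_{x,0+}=\SO_{2a+1}(\F)\times\prod_i\GL_{j_i}(\F)\times\OO^\pm_{2b}(\F),
\]
and the transition functors are Harish-Chandra restrictions. The simplex of $V^-$ consists of the faces with $b\ge1$. So the two groups together assign to a face the category $\Rep L$, for $L=\SO_{2a+1}\times\prod\GL_{j_i}\times\OO_{2b}$. Restriction is right adjoint to induction. Theorem \ref{T:finite} therefore turns the data on vertices, edges and triangles into a balanced functor.

For $W$, twist $N_x$ by $\varepsilon_x^{-1}$. It becomes a representation of
\[
\Sp_{2a}(\F)\times\prod_i\GL_{j_i}(\F)\times\Sp_{2b}(\F).
\]
By (W2), each transition functor becomes a Harish-Chandra restriction, twisted by $\eta\circ\det$ on the general linear factors that split off from $\Sp_{2a}$. The underlying modules and maps are unchanged, so the cocycle condition is unchanged.

By Theorem \ref{T:finite} we obtain balanced functors on $\cL(\{1\})\otimes\cR(\{1\})$, where $\cA$ acts on the first factor after its colors are multiplied by $\eta$. Multiplying all colors of the first factor by $\eta$ removes this twist and replaces $\cL(\{1\})$ by $\cL(\{\eta\})$.
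\end{proof}

The two descriptions differ only in the end at which the color $1$ is placed.

\begin{Thm}\label{T:zero}
There is an equivalence $\G_n^{\le0}\cong\SS_n^{\le0}$.
\end{Thm}

\begin{proof}
Let $\sS$ be one of our three kinds of $2$-category. Write $\sS_\circ$ for the part on sequences in which every color is $1$, and $\sS_\bullet$ for the part on sequences in which no color is $1$.

Split a sequence $\chi$ into its subsequences $\chi_\circ$ and $\chi_\bullet$ of these two kinds, keeping the order within each. Permuting the variables of $R$ accordingly, on the left and on the right of each bimodule, gives a $2$-functor
\begin{equation}\label{E:sort}
\sS\longrightarrow\bigsqcup\sS_\circ\boxtimes\sS_\bullet,
\end{equation}
where the union is over the lengths of the two subsequences. Indeed, a generator that exchanges the color $1$ with another color is some $R_s$, and it goes to the identity bimodule. Every other generator goes to a generator of one of the two factors.

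This $2$-functor is surjective on objects and bijective on $2$-morphisms. Every generator of the target is the image of a generator, for a suitable interleaving of $\chi_\circ$ and $\chi_\bullet$. Any two interleavings are joined by generators that go to the identity. So \eqref{E:sort} is an equivalence on each category of $1$-morphisms. It commutes with $F$, and hence induces an equivalence on traces. It also commutes with concatenation.

Next, the external product
\[
\Tr\sS_\circ\otimes\Tr\sS_\bullet\longrightarrow\Tr(\sS_\circ\boxtimes\sS_\bullet)
\]
is a Morita equivalence. Without the restrictions on colors, this is Theorem \ref{T:finite}(2) for a product of two groups; for $\Sigma=\{\eta\}$ one first multiplies the colors by $\eta$. The restrictions on colors cut out corresponding direct factors.

We have obtained Morita equivalences, compatible with concatenation,
\[
\cA\sim\cA_\circ\otimes\cA_\bullet,\qquad\cL\sim\cL_\circ\otimes\cL_\bullet,\qquad\cR\sim\cR_\circ\otimes\cR_\bullet.
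\]
The definition of a balanced functor involves only modules over $\cL\otimes\cR$, $\cL\otimes\cA\otimes\cR$ and $\cL\otimes\cA\otimes\cA\otimes\cR$, and the restriction functors between them. So $\DD_n(\Sigma,\Sigma')$ is equivalent to the category of modules over the degree $n$ part of
\[
\cL_\circ(\Sigma)\otimes\cR_\circ(\Sigma')\otimes\cL_\bullet(\Sigma)\otimes\cR_\bullet(\Sigma')
\]
that carry commuting balancings for $\cA_\circ$ and for $\cA_\bullet$.

The last two factors depend only on whether $\eta$ lies in $\Sigma$ and in $\Sigma'$. They are therefore the same for the two pairs in Lemma \ref{L:model}. The first two factors are
\[
\cL_\circ(\emptyset)\otimes\cR_\circ(\{1\})\ \text{ for }\G_n,\qquad\cL_\circ(\{1\})\otimes\cR_\circ(\emptyset)\ \text{ for }\SS_n.
\]
Reversing the order of the coordinates exchanges $\cL_\circ(\Sigma)$ with $\cR_\circ(\Sigma)$ and reverses the product of $\cA_\circ$. Apply this reversal to the first two factors, exchange them, and invert the balancing for $\cA_\circ$. This gives the required equivalence.
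\end{proof}

\begin{Rmk}
In the metaplectic group, the cover enters this argument only through the character $\eta\circ\det$ in (W2). Without it one would obtain $\DD_n(\{1\},\{1\})$, which is the depth zero category of the linear group $\Sp(W)$.
\end{Rmk}

\section{Equivalence of categories between $\G_n$ and $\SS_n$}

\begin{Thm}\label{T:main}
Let $p$ be odd and let $\ell\nmid2p$. For every commutative $\Zl$-algebra $A$ there is an $A$-linear equivalence
\[
\mathcal E_A:\G_n(A)\xrightarrow{\ \sim\ }\SS_n(A).
\]
These equivalences preserve depth and commute with extension and restriction of scalars.
\end{Thm}

\begin{proof}
First let $A=\Lambda$. The depths that occur in rank at most $n$ form a discrete set. We show by induction on $r$ that the depth $r$ factors of $\G_j$ and $\SS_j$ are equivalent for all $j\le n$.

For $r=0$ this is Theorem \ref{T:zero}. For $r>0$, Lemma \ref{L:rank} and Theorem \ref{T:split} identify the two factors with
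\[
\prod_{m=1}^j\G_{j-m}^{<r}\otimes\G_m^{r,m}\qquad\text{and}\qquad\prod_{m=1}^j\SS_{j-m}^{<r}\otimes\SS_m^{r,m}.
\]
These are equivalent by induction and Theorem \ref{T:pure}. The product over $r$ gives $\mathcal E_\Lambda$.

A representation over $A$ is a representation $\pi$ over $\Lambda$ together with a $\Lambda$-algebra map $A\to\End(\pi)$. So $\mathcal E_\Lambda$ induces $\mathcal E_A$, compatibly with restriction of scalars. Compatibility with extension of scalars follows by adjunction.
\end{proof}

Recall that a \emph{lattice} in an irreducible $\Ql$-representation is an admissible $\Zl$-subrepresentation that spans it. The representation is \emph{integral} if it has a lattice. The \emph{decomposition number} $d(\pi,\tau)$ is the multiplicity of an irreducible $\Fl$-representation $\tau$ in the reduction of a lattice of $\pi$.

\begin{Cor}
Let $p$ be odd and let $\ell\nmid2p$.
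\begin{enumerate}
\item Over $\Ql$ and over $\Fl$, the functor $\mathcal E$ gives a bijection from the irreducible genuine representations of $\Spt(W)$ to the disjoint union of the sets of irreducible representations of $\SO(V^+)$ and $\SO(V^-)$. It preserves depth and all $\operatorname{Ext}$ groups.
\item An irreducible genuine $\Ql$-representation $\pi$ is integral if and only if $\mathcal E\pi$ is integral. In that case $d(\pi,\tau)=d(\mathcal E\pi,\mathcal E\tau)$ for all $\tau$.
\item The centers of $\G_n(\Zl)$ and $\SS_n(\Zl)$ are isomorphic $\Zl$-algebras, and the $\ell$-blocks correspond bijectively.
\end{enumerate}
\end{Cor}

\begin{proof}
Parts (1) and (3) are immediate. A representation $\sigma$ is admissible if and only if $\Hom(P,\sigma)$ is a finitely generated $\Zl$-module for every finitely generated projective $P$. So $\mathcal E$ and its inverse preserve admissibility. They commute with extension of scalars to $\Ql$ and to $\Fl$, so they take lattices to lattices and reductions to reductions. This proves (2).
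\end{proof}

\begin{Rmk}
Taking $A=\Ql\cong\mathbb C$ gives an equivalence of the full complex categories by a purely local argument, valid also for local function fields. Over $p$-adic fields we have not compared it with the equivalence of \cite{HW}, nor computed its effect on Langlands parameters.
\end{Rmk}

\begin{Rmk}
The assumption that $p$ is odd is used throughout: for the Cayley transform, for square roots in pro-$p$ groups, and for the splitting of the cover over such groups. The method therefore says nothing about the case $p=2$ treated in \cite{TW}. The assumption that $\ell$ is odd is used in \S3, where $\eta$ must be a color and the ideals $I_s$ must be prime.
\end{Rmk}

\end{document}
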